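\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\rest}{{\lfloor}}
\newcommand{\step}[1]{\par\vspace{3mm}\noindent{\bf #1. }}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propo}[theorem]{Proposition}

\numberwithin{equation}{section}

\begin{document}

\title[The Riesz transform, rectifiability, and corners]{The Riesz transform, rectifiability, and corners of the Newtonian potential}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We give a short and elementary proof of a theorem of Nazarov, Tolsa and Volberg: a set $E\subset\R^{n+1}$ with $\HH^n(E)<\infty$ is $n$-rectifiable whenever the $n$-dimensional Riesz transform is bounded in $L^2(\HH^n\rest E)$. The proof rests on an estimate of Alexandrov--Bakelman--Pucci type for a rising sun envelope. The same argument shows, without any $Tb$ theorem, that purely $n$-unrectifiable compact sets of finite $\HH^n$ measure are removable for Lipschitz harmonic functions.
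\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to prove directly that, in codimension one, the $L^2$ boundedness of the Riesz transform on a set of finite Hausdorff measure forces the set to be rectifiable. We show that the associated Newtonian potential has a corner at almost every point of the set, and that such corners lie on countably many Lipschitz graphs.

We begin with the notation. Let $n\geq1$ and $K(x)=x/|x|^{n+1}$ for $x\in\R^{n+1}\setminus\{0\}$. For a finite Borel measure $\mu$ in $\R^{n+1}$, a function $f\in L^2(\mu)$ and $\ve>0$, put
$$
R_{\mu,\ve}f(x)=\int_{|x-y|>\ve}K(x-y)\,f(y)\,d\mu(y),\qquad R_\ve\mu=R_{\mu,\ve}1.
$$
The Riesz transform $R_\mu$ is said to be bounded in $L^2(\mu)$ when the norms of the operators $R_{\mu,\ve}$ in $L^2(\mu)$ have a bound independent of $\ve$. A set is $n$-rectifiable when $\HH^n$-almost all of it can be covered by countably many $n$-dimensional $C^1$ manifolds or, equivalently, by countably many Lipschitz graphs over $n$-planes \cite[Chapter 15]{Mattila}. It is purely $n$-unrectifiable when all its $n$-rectifiable subsets are $\HH^n$-null.

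The following is the main theorem of Nazarov, Tolsa and Volberg in \cite{NToV2}.

\begin{theorem}\label{teo1}
If $E\subset\R^{n+1}$ satisfies $\HH^n(E)<\infty$ and $R_{\HH^n\rest E}$ is bounded in $L^2(\HH^n\rest E)$, then $E$ is $n$-rectifiable.
\end{theorem}

For $n=1$ this goes back to the curvature method \cite{MV} and the theorem of David and L\'eger \cite{Leger}. The proof for general $n$ in \cite{NToV2} depends on three deep results. The theorem of Eiderman, Nazarov and Volberg \cite{ENV} disposes of the points of zero lower density. A covering argument of Pajot \cite{Pajot}, together with non-homogeneous Calder\'on--Zygmund theory, reduces what is left to Ahlfors--David regular measures. These are then handled by the main theorem of \cite{NToV1} and a criterion of David and Semmes \cite{DS} for uniform rectifiability. See \cite{Tolsa} for a recent survey. More recently, a solution of the Ahlfors--David regular problem in the remaining codimensions has appeared in \cite{OpenAI}. It proceeds by propagation of flatness and again relies on \cite{DS}.

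None of these results is used below. The proof needs no Calder\'on--Zygmund theory, dyadic lattices or flatness coefficients, and the lower density plays no role in it. Its prerequisites are the two density theorems recalled in Subsection \ref{secstat} and the basic properties of Sobolev and subharmonic functions.

Here is the idea. Let $u$ be the Newtonian potential of $\mu=\HH^n\rest E$. Since $\mu$ has positive upper density, at a typical point $x$ some blow-up of $u$ is subharmonic and not harmonic. This blow-up can be touched from below by strictly subharmonic polynomials, with at least two different slopes. The key estimate, Proposition \ref{propokey}, shows that each such slope is nearly a lower bound for the one-sided derivatives of $u$ on a fixed portion of the measure near $x$. By Lebesgue differentiation it is then a lower bound at $x$ itself. Two different slopes produce a corner at $x$.

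To our knowledge, Proposition \ref{propokey} and this use of it are new, but several of the ingredients are not. The proposition is modelled on the Alexandrov--Bakelman--Pucci estimate \cite[Chapter 3]{CC}. The convex envelope is replaced by the envelope from F.~Riesz's rising sun lemma, and the Hessian determinant by the expression $\partial_e\psi\,\Delta\psi$, which is a divergence by Rellich's identity. The existence of two slopes is a form of the known fact that a viscosity supersolution need not be tested where the gradient of the test function vanishes \cite{JLM}, \cite{IS}. The relation between truncated Riesz transforms and difference quotients of the potential is well known (see, for instance, \cite{CV}), and blow-up arguments have been applied to Riesz transforms in \cite{NToV1} and \cite{JN}, among others. The cone argument which places the corners on Lipschitz graphs is classical (compare \cite[Lemma 15.13]{Mattila}).

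The method is qualitative: we do not recover the uniform rectifiability obtained in \cite{NToV1} for regular measures. It is also tied to the Laplacian, and hence to codimension one.

The same argument applies to removable singularities. A compact set $E$ is called removable for Lipschitz harmonic functions when, for all open $\Omega\subset\R^{n+1}$, a real Lipschitz function on $\Omega$ which is harmonic in $\Omega\setminus E$ is necessarily harmonic in $\Omega$.

\begin{theorem}\label{teo2}
A compact set $E\subset\R^{n+1}$ with $\HH^n(E)<\infty$ is removable for Lipschitz harmonic functions if and only if it is purely $n$-unrectifiable.
\end{theorem}

This is due to David and Mattila \cite{DM} for $n=1$ and to Nazarov, Tolsa and Volberg \cite{NToV2} in general. In both cases the hard implication, from pure unrectifiability to removability, goes through a non-homogeneous $Tb$ theorem (in \cite{NToV2}, by way of \cite{Vo}). We obtain it by applying our Main Lemma to the Lipschitz function itself.

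\section{The main lemma}

\subsection{Statement of the Main Lemma}\label{secstat}

Balls $B(x,r)$ are closed, $|A|$ is the Lebesgue measure of $A$, and Laplacians are taken in the sense of distributions. We write $c$ for constants which may vary from line to line.

Let $E\subset\R^{n+1}$ be a Borel set with $\HH^n(E)<\infty$, and let $\mu=\HH^n\rest E$. We will use two classical facts. The first is that
\begin{equation}\label{eqdens}
0<\limsup_{r\to0}\frac{\mu(B(x,r))}{r^n}<\infty\qquad\mbox{for $\mu$-a.e.\ $x$}
\end{equation}
(see \cite[Theorem 6.2]{Mattila}). The second is the Lebesgue differentiation theorem for $\mu$ (see \cite[Chapter 2]{Mattila}). Combined with \eqref{eqdens}, it gives, for each bounded Borel function $F$,
\begin{equation}\label{eqleb}
\lim_{r\to0}\frac1{r^n}\int_{B(x,r)}|F-F(x)|\,d\mu=0\qquad\mbox{for $\mu$-a.e.\ $x$.}
\end{equation}

\begin{lemma}[Main Lemma]\label{mainlemma}
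Let $\Omega\subset\R^{n+1}$ be open, let $E\subset\Omega$ be a Borel set with $\HH^n(E)<\infty$, and put $\mu=\HH^n\rest E$. Let $u\in W^{1,2}_{loc}(\R^{n+1})$ be real and continuous, with $\Delta u=f\mu$ in $\Omega$ for some bounded Borel function $f$. Suppose that there are a constant $c_0$ and vectors $p(x,r)\in\R^{n+1}$, Borel in $x$, such that for all $x\in\R^{n+1}$ and $r>0$:
\begin{itemize}
\item[(a)] $|u(x+z)-u(x)-p(x,r)\cdot z|\leq c_0\,r$ \ whenever $|z|\leq r$;
\item[(b)] $\displaystyle\int_{B(x,r)}|p(y,h)-p(x,r)|^2\,d\mu(y)\leq c_0\,r^n$ \ whenever $0<h\leq r/2$.
\end{itemize}
Then the set $\{x\in E:f(x)\neq0\}$ is $n$-rectifiable.
\end{lemma}

A Lipschitz function satisfies (a) and (b) with $p=0$. For the Newtonian potential, $p$ will be the truncated Riesz transform. We check this first and prove the Main Lemma in Section \ref{secproof}.

\subsection{Proof of Theorem \ref{teo1} using the Main Lemma \ref{mainlemma}}

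Replacing $E$ by a Borel superset of the same measure does not change $\HH^n\rest E$ on Borel sets, so we may take $E$ to be Borel. By \eqref{eqdens}, the Borel sets
$$
E_k=\bigl\{x\in E\cap B(0,k):\ \HH^n(E\cap B(x,r))\leq k\,r^n\mbox{ for all $r>0$}\bigr\},\qquad k\geq1,
$$
cover $\HH^n$-almost all of $E$. It therefore suffices to treat one of them. The measure $\mu=\HH^n\rest E_k$ has compact support, $R_\mu$ is bounded in $L^2(\mu)$, and
\begin{equation}\label{eqgrowth}
\mu(B(x,r))\leq c\,r^n\qquad\mbox{for all $x\in\R^{n+1}$, $r>0$.}
\end{equation}

Let $\varphi(t)=\int_1^t s^{-n}\,ds$ and $\Phi(x)=\varphi(|x|)$. Then $\nabla\Phi=K$, and $\Delta\Phi$ is a point mass $\kappa>0$ at the origin. From \eqref{eqgrowth} we get, for all $x$ and $r$,
\begin{align}
\int_{B(x,r)}|\Phi(x-y)-\varphi(r)|\,d\mu(y)&=\int_0^r\frac{\mu(B(x,t))}{t^n}\,dt\leq c\,r,\label{eqnear}\\
\int_{|x-y|>r}\frac{d\mu(y)}{|x-y|^{n+1}}&\leq\frac cr.\label{eqfar}
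\end{align}
Define
$$
u(x)=\int\Phi(x-y)\,d\mu(y),\qquad p(x,r)=R_{2r}\mu(x).
$$
By \eqref{eqnear}, $u$ is the uniform limit of the continuous functions $\max(\Phi,\varphi(r))*\mu$ as $r\to0$. Thus $u$ is continuous, and $\Delta u=\kappa\mu$. Like any continuous subharmonic function, $u$ belongs to $W^{1,2}_{loc}$, by Caccioppoli's inequality for its mollifications.

To check (a), let $|z|\leq r$ and write
\begin{multline*}
u(x+z)-u(x)-p(x,r)\cdot z=\int_{B(x,2r)}\bigl[\Phi(x+z-y)-\Phi(x-y)\bigr]\,d\mu(y)\\
+\int_{|x-y|>2r}\bigl[\Phi(x+z-y)-\Phi(x-y)-K(x-y)\cdot z\bigr]\,d\mu(y).
\end{multline*}
In the first integral we add and subtract $\varphi(3r)$, and apply \eqref{eqnear} to the balls $B(x+z,3r)$ and $B(x,3r)$. In the second one the integrand is at most $c\,r^2|x-y|^{-n-1}$ in absolute value, and we apply \eqref{eqfar}. Both integrals are bounded by $c\,r$.

To check (b), let $y\in B(x,r)$ and $0<h\leq r/2$. Points outside $B(x,2r)$ are at distance greater than $2h$ from $y$, so
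$$
p(y,h)-p(x,r)=R_{\mu,2h}\chi_{B(x,2r)}(y)+\int_{|x-z|>2r}\bigl[K(y-z)-K(x-z)\bigr]\,d\mu(z).
$$
The last integrand has modulus at most $c\,r\,|x-z|^{-n-1}$, so the integral is bounded by \eqref{eqfar}. Now (b) follows from the $L^2(\mu)$ boundedness of $R_\mu$ and \eqref{eqgrowth}.

The Main Lemma, with $\Omega=\R^{n+1}$ and $f=\kappa$, shows that $E_k$ is $n$-rectifiable. \qed

\section{Proof of the Main Lemma \ref{mainlemma}}\label{secproof}

For a continuous function $w$, a unit vector $e$ and $h>0$, we denote
$$
\delta_{e,h}w(x)=\frac{w(x+he)-w(x)}h,\qquad D_ew(x)=\liminf_{h\to0+}\delta_{e,h}w(x).
$$
The lower one-sided derivative $D_ew$ is a Borel function with values in $[-\infty,+\infty]$. The next proposition is the heart of the paper.

\begin{propo}\label{propokey}
Let $w\in W^{1,2}_{loc}(\R^{n+1})$ be continuous, and positive on the boundary of a ball $B$. Suppose that, in the open set $U=\{x\in B:w(x)<0\}$,
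$$
\Delta w\leq\sigma-\lambda\,dx,
$$
where $\sigma$ is a finite positive Borel measure on $U$ and $\lambda>0$ is a constant. Let $e$ be a unit vector, let $\ve>0$, and assume that
$$
M=\limsup_{h\to0+}\|\ve+\delta_{e,h}w\|_{L^2(\sigma)}<\infty.
$$
Then
$$
\lambda\,\ve\,|U|\leq M\,\sigma\bigl(\{x\in U:D_ew(x)\geq-\ve\}\bigr)^{1/2}.
$$
\end{propo}

\begin{proof}
Let $g=\min(w,0)$ in $B$ and $g=0$ outside $B$. Since $\overline U$ lies in the interior of $B$, the function $g$ is continuous, compactly supported, and in $W^{1,2}$. Also,
\begin{equation}\label{eqgw}
\delta_{e,h}g\leq\delta_{e,h}w\quad\mbox{in $U$},\qquad\mbox{for $0<h<\dist(U,\partial B)$.}
\end{equation}
Fix such an $h$. We introduce an envelope of $g$, a weight, and a contact set:
\begin{gather*}
\psi(x)=\min_{k=0,1,2,\ldots}\bigl[g(x+khe)+\ve kh\bigr],\\
m=\ve+\delta_{e,h}\psi,\qquad C_h=\{x\in U:\psi(x)=g(x)\}.
\end{gather*}
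We have $\psi\leq g\leq0$, and only the indices $k\leq\|g\|_\infty/(\ve h)$ matter in the minimum. Hence $\psi$ is also continuous, compactly supported, and in $W^{1,2}$. The identity
$\psi(x)=\min\bigl(g(x),\,\psi(x+he)+\ve h\bigr)$
shows that
\begin{equation}\label{eqm}
m\geq0\ \mbox{ everywhere},\qquad\psi=g\ \mbox{ in the open set $\{m>0\}$.}
\end{equation}
We claim that
\begin{equation}\label{eqchain}
\lambda\,\ve\,|U|\ \leq\ \lambda\int_Um\,dx\ \leq\ \int_Um\,d\sigma\ \leq\ \int_{C_h}(\ve+\delta_{e,h}w)\,d\sigma.
\end{equation}

For the first inequality, let $V=\{\psi<0\}\supset U$. In $V\setminus U$ we have $\psi<0=g$, and so $m=0$ there by \eqref{eqm}. Moreover $\int_V\psi(x+he)\,dx\geq\int_{\R^{n+1}}\psi\,dx=\int_V\psi\,dx$, because $\psi\leq0$. Therefore
$$
\int_Um\,dx=\int_Vm\,dx=\ve\,|V|+\int_V\delta_{e,h}\psi\,dx\geq\ve\,|U|.
$$

For the second inequality, recall that $\nabla m=0$ a.e.\ in $\{m=0\}$. Hence, by \eqref{eqm} and the Cauchy--Schwarz inequality,
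\begin{equation}\label{eqrellich}
\begin{split}
\int\nabla g\cdot\nabla m\,dx&=\int\nabla\psi\cdot\nabla m\,dx\\
&=\frac1h\int\bigl(\nabla\psi(x)\cdot\nabla\psi(x+he)-|\nabla\psi(x)|^2\bigr)\,dx\leq0.
\end{split}
\end{equation}
Let $\rho:\R\to[0,1]$ be smooth, non-increasing, and zero in a neighborhood of $0$. The function $\zeta=m\,\rho(g)$ is non-negative, continuous, in $W^{1,2}$, and compactly supported in $U$. By mollification, it is an admissible test function for the inequality $\Delta g\leq\sigma-\lambda\,dx$, which holds in $U$. Since $m\,\rho'(g)\,|\nabla g|^2\leq0$, we obtain
$$
\int\zeta\,d\sigma-\lambda\int\zeta\,dx\geq-\int\nabla g\cdot\nabla\zeta\,dx\geq-\int\rho(g)\,\nabla g\cdot\nabla m\,dx.
$$
Now let $\rho$ tend pointwise to $\chi_{(-\infty,0)}$. As $\nabla g=0$ a.e.\ outside $U$, dominated convergence and \eqref{eqrellich} give $\int_Um\,d\sigma-\lambda\int_Um\,dx\geq0$.

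For the third inequality, note that $m=0$ in $U\setminus C_h$ by \eqref{eqm}. In $C_h$ we have $\delta_{e,h}\psi\leq\delta_{e,h}g\leq\delta_{e,h}w$, by $\psi\leq g$ and \eqref{eqgw}. This proves \eqref{eqchain}, and therefore
$$
\lambda\,\ve\,|U|\leq\|\ve+\delta_{e,h}w\|_{L^2(\sigma)}\,\sigma(C_h)^{1/2}.
$$

Finally, $C_h$ consists of those $x\in U$ for which $g(x+te)\geq g(x)-\ve t$ whenever $t$ is a positive integer multiple of $h$. So the sets $C_{2^{-i}}$ decrease as $i$ grows. At a point $x$ of their intersection the last inequality holds for all $t>0$, by continuity, and then $D_ew(x)\geq-\ve$ by \eqref{eqgw}. Taking $h=2^{-i}$ and letting $i\to\infty$ completes the proof.
\end{proof}

\begin{proof}[\bf Proof of the Main Lemma \ref{mainlemma}]
Since $u$ may be replaced by $-u$, it is enough to consider the set $\{x\in E:f(x)>0\}$. Let $\Sigma=\{\pm e_1,\ldots,\pm e_{n+1}\}$ be the set of coordinate directions.

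We start with two consequences of (a). First, for all $y$, all $h>0$ and all unit vectors $e$,
\begin{equation}\label{eqquot}
|\delta_{e,h}u(y)-p(y,h)\cdot e|\leq c_0.
\end{equation}
Second, if $B(y,h)\subset B(x,r)$, then comparing the two affine approximations of $u$ in the smaller ball gives $|p(y,h)-p(x,r)|\leq3c_0\,r/h$. We apply this to $B(x,r)\subset B(x,2r)$, to $B(y,r)\subset B(x,2r)$, and then to balls centered at $y$ with successively halved radii. The result is
\begin{equation}\label{eqlog}
|p(y,h)-p(x,r)|\leq c\,\log\frac{2r}h\qquad\mbox{for $y\in B(x,r)$, $0<h\leq r$.}
\end{equation}

\step{Choice of a point}
For $\mu$-a.e.\ $x\in E$ with $f(x)>0$, the following hold:
\begin{itemize}
\item[(i)] the conclusions of \eqref{eqdens} and of \eqref{eqleb} with $F=f$ are valid at $x$;
\item[(ii)] $D_eu(x)<+\infty$ for every $e\in\Sigma$;
\item[(iii)] for every $e\in\Sigma$ and every rational $s>D_eu(x)$,
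$$
\mu\bigl(B(x,r)\cap\{D_eu\geq s\}\bigr)=o(r^n)\qquad\mbox{as $r\to0$.}
$$
\end{itemize}
Indeed, by (b) and \eqref{eqquot}, the functions $\delta_{e,h}u$ stay bounded in $L^2(\mu\rest B)$ as $h\to0$, for every ball $B$. So (ii) follows from Fatou's lemma. Property (iii) is \eqref{eqleb} for the characteristic functions of the countably many sets $\{D_eu\geq s\}$.

We fix such a point $x$. From now on, constants may depend on $x$.

\step{The blow-up}
By (i), there are radii $r_j\to0$ with $B(x,r_j)\subset\Omega$ and $\inf_jr_j^{-n}\mu(B(x,r_j/2))>0$. Put $B_0=B(0,1)$, $p_j=p(x,r_j)$, and
$$
u_j(y)=\frac{u(x+r_jy)-u(x)}{r_j}-p_j\cdot y,\qquad\mu_j(A)=\frac{\mu(x+r_jA)}{r_j^n}.
$$
Then $\mu_j(B_0)\leq c$, and $\Delta u_j=f(x+r_j\,\cdot)\,\mu_j$ in a neighborhood of $B_0$. By \eqref{eqquot},
$$
|\delta_{e,h}u_j(y)|\leq c_0+|p(x+r_jy,r_jh)-p(x,r_j)|.
$$
So (b) and \eqref{eqlog} yield, for all $j$, all unit vectors $e$, and $0<h\leq1/2$,
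\begin{equation}\label{eqbounds}
\int_{B_0}|\delta_{e,h}u_j|^2\,d\mu_j\leq c,\qquad\sup_{B_0}|\delta_{e,h}u_j|\leq c\,\log\frac2h.
\end{equation}
By the second bound the functions $u_j$ are equicontinuous in $B_0$, and they vanish at the origin. Passing to a subsequence, we may assume that $u_j\to v$ uniformly in $B_0$. For every smooth $\zeta$ supported in the interior of $B_0$, property (i) gives
$$
\int v\,\Delta\zeta\,dy=f(x)\,\lim_{j\to\infty}\int\zeta\,d\mu_j.
$$
Since $f(x)>0$ and $\inf_j\mu_j(B(0,1/2))>0$, the function $v$ is subharmonic, but not harmonic, in the interior of $B_0$.

\step{Existence of two contact slopes}
Call $\xi\in\R^{n+1}$ a \emph{contact slope} if there are an interior point $y_0$ of $B_0$ and a quadratic polynomial $P$ such that
$$
\Delta P>0,\qquad v-P\mbox{ has a local minimum at $y_0$},\qquad\nabla P(y_0)=\xi.
$$
We claim that there are at least two contact slopes.

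Let $H$ be the harmonic function in $B_0$ with the same boundary values as $v$. Then $v-H$ vanishes on $\partial B_0$ and is negative somewhere inside. Hence, for small $a>0$, the function $v-H-2a|y|^2$ attains its minimum over $B_0$ at an interior point $y_0$. Let $T$ be the second order Taylor polynomial of $H+2a|y|^2$ at $y_0$, and set $P=T-a|y-y_0|^2$. Then $\Delta P=2a(n+1)>0$, and $y_0$ is the only minimum point of $v-P$ in some small ball $B\subset B_0$ centered at $y_0$. In particular, $\xi=\nabla P(y_0)$ is a contact slope.

The Hessian of $P$ has an eigenvalue $\alpha>0$. Let $q\neq0$ be a corresponding eigenvector, so short that $v-P-q\cdot y$ attains its minimum over $B$ at an interior point $y_1$. Then $\xi'=\nabla P(y_1)+q$ is a contact slope too. By the minimality of $y_1$ and $y_0$,
$$
q\cdot(y_1-y_0)\geq(v-P)(y_1)-(v-P)(y_0)\geq0.
$$
Thus $(\xi'-\xi)\cdot q=\alpha\,q\cdot(y_1-y_0)+|q|^2>0$, and so $\xi'\neq\xi$.

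\step{Contact slopes bound the derivatives of $u$ at $x$}
Next we show that, for every contact slope $\xi$ and every $e\in\Sigma$,
\begin{equation}\label{eqslope}
D_eu(x)\geq\limsup_{j\to\infty}\,(p_j+\xi)\cdot e.
\end{equation}

Let $P$ and $y_0$ be associated with $\xi$, and fix $\ve>0$. After subtracting a small multiple of $|y-y_0|^2$ from $P$, we may assume that the local minimum at $y_0$ is strict. Take a ball $B\subset B_0$ centered at $y_0$, so small that $|\nabla P-\xi|\leq\ve$ in $B$ and $v-P>(v-P)(y_0)$ on $\partial B$. By adding a constant to $P$, we make $v-P$ negative at $y_0$ and positive on $\partial B$.

Put $w_j=u_j-P$ and $U_j=\{y\in B:w_j(y)<0\}$. For large $j$, the function $w_j$ is positive on $\partial B$, and $U_j$ contains a fixed ball around $y_0$. We apply Proposition \ref{propokey} to $w_j$, with $\sigma=(\sup|f|)\,\mu_j\rest U_j$ and $\lambda=\Delta P$. The quantity $M$ is bounded independently of $j$, by the first estimate in \eqref{eqbounds} and $\mu_j(B_0)\leq c$. So there is $\gamma>0$ such that
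$$
\mu_j\bigl(\{y\in B:D_ew_j(y)\geq-\ve\}\bigr)\geq\gamma\qquad\mbox{for all large $j$.}
$$
Since $D_ew_j(y)=D_eu(x+r_jy)-(p_j+\nabla P(y))\cdot e$, this implies
$$
\mu\bigl(B(x,r_j)\cap\{D_eu\geq(p_j+\xi)\cdot e-2\ve\}\bigr)\geq\gamma\,r_j^n.
$$
If $s>D_eu(x)$ is rational, then (iii) forces $(p_j+\xi)\cdot e-2\ve<s$ for all large $j$. As $s$ and $\ve$ are arbitrary, \eqref{eqslope} follows.

\step{The function $u$ has a corner at $x$}
By \eqref{eqslope} and (ii), the sequence $p_j$ is bounded. Let $p_\infty$ be one of its limit points. Then
\begin{equation}\label{eqslope2}
D_eu(x)\geq(p_\infty+\xi)\cdot e\qquad\mbox{for all $e\in\Sigma$ and all contact slopes $\xi$.}
\end{equation}
In particular, $D_eu(x)>-\infty$ for all $e\in\Sigma$. Since $\Sigma=-\Sigma$, \eqref{eqquot} shows that $p(x,h)$ stays bounded as $h\to0$. So by (a), for every large enough integer $k$,
\begin{equation}\label{eqlip}
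|u(x+z)-u(x)|\leq k\,|z|\qquad\mbox{for $|z|\leq1/k$.}
\end{equation}
Now take two different contact slopes $\xi,\xi'$. Choose $e\in\Sigma$ and a rational $s$ such that
$$
(p_\infty+\xi')\cdot e<s<(p_\infty+\xi)\cdot e.
$$
By \eqref{eqslope2}, $D_eu(x)>s$ and $D_{-e}u(x)>-s$. Thus, for every large enough integer $k$,
\begin{equation}\label{eqcorner}
u(x+te)-u(x)\geq s\,t+\frac{|t|}k\qquad\mbox{for $-1/k\leq t\leq1/k$.}
\end{equation}

\step{Corners lie on Lipschitz graphs}
For $e\in\Sigma$, rational $s$ and integer $k\geq1$, let $A_{e,s,k}$ be the set of all points $x$ satisfying \eqref{eqlip} and \eqref{eqcorner}. We have proved that these countably many sets cover $\mu$-almost all of $\{f>0\}$.

Let $x,x'\in A_{e,s,k}$ with $|x-x'|\leq1/k$, and write $x'-x=te+z$ with $z\perp e$. Using first \eqref{eqcorner} and then \eqref{eqlip}, each at both points, we get
\begin{align*}
\frac{2|t|}k&\leq\bigl[u(x+te)-u(x)\bigr]+\bigl[u(x'-te)-u(x')\bigr]\\
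&=\bigl[u(x'-z)-u(x')\bigr]+\bigl[u(x+z)-u(x)\bigr]\leq2k\,|z|.
\end{align*}
That is, $|t|\leq k^2|z|$. Hence every subset of $A_{e,s,k}$ of diameter at most $1/k$ lies in a Lipschitz graph over $e^\perp$. So each $A_{e,s,k}$ is $n$-rectifiable, and the Main Lemma is proved.
\end{proof}

\section{Proof of Theorem \ref{teo2}}

A removable compact set of finite $\HH^n$ measure is purely $n$-unrectifiable. For this known implication we refer, as in \cite{NToV2}, to Mattila and Paramonov \cite{MP}.

For the converse, let $E$ be compact and purely $n$-unrectifiable, with $\HH^n(E)<\infty$. Let $u$ be Lipschitz in an open set $\Omega$ and harmonic in $\Omega\setminus E$, and extend it to a Lipschitz function on $\R^{n+1}$. It is a standard fact that
\begin{equation}\label{eqrep}
\Delta u=f\,\HH^n\rest(E\cap\Omega)\quad\mbox{in $\Omega$, for some bounded Borel function $f$.}
\end{equation}
We include the short proof. Take $\zeta\in C_c^\infty(\Omega)$ and $\tau>0$. Cover the compact set $F=E\cap\supp\zeta$ by the interiors of finitely many balls, with radii $r_i\leq\tau$ such that $\sum_ir_i^n\leq c\,\HH^n(F)+\tau$. Let $G$ be the union of these balls. Outside $F$, the field $\zeta\,\nabla u$ is smooth and its divergence is $\nabla\zeta\cdot\nabla u$. By the divergence theorem,
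$$
\biggl|\int_{\R^{n+1}\setminus G}\nabla\zeta\cdot\nabla u\,dx\biggr|\leq c\,\|\zeta\|_\infty\,\HH^n(\partial G)\leq c\,\|\zeta\|_\infty\bigl(\HH^n(F)+\tau\bigr),
$$
where $c$ depends only on $n$ and the Lipschitz constant of $u$. Since $|G|\leq c\,\tau\sum_ir_i^n$, letting $\tau\to0$ gives
$$
\biggl|\int u\,\Delta\zeta\,dx\biggr|\leq c\,\|\zeta\|_\infty\,\HH^n(E\cap\supp\zeta).
$$
Thus $\Delta u$ is a real measure in $\Omega$ with $|\Delta u|(A)\leq c\,\HH^n(E\cap A)$ for all open $A\subset\Omega$, and hence for all Borel $A\subset\Omega$. The Radon--Nikodym theorem now yields \eqref{eqrep}.

By the Main Lemma with $p=0$, the set $\{x\in E\cap\Omega:f(x)\neq0\}$ is $n$-rectifiable. As $E$ is purely $n$-unrectifiable, this set is $\HH^n$-null. So $\Delta u=0$ in $\Omega$, and $u$ is harmonic there by Weyl's lemma. \qed

\end{document}
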